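\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Zn}{\mathcal Z}
\newcommand{\LP}{\mathcal P}
\newcommand{\id}{\mathsf{id}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{On the centralizer of a transcendental entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Julia--Fatou--Ritt theorem for transcendental entire functions of order less than $1/2$: every non-constant entire function commuting with such a function is a rotation of finite order or shares an iterate with it. More generally, we classify the commuting pairs of transcendental entire functions whose sublevel sets have only bounded components. Up to powers of one affine symmetry, the two functions are iterates of the same entire function.

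The proof transfers Ritt's decomposition theory to proper self-maps of the disc, and then excludes ``irrational iterates'' by a growth argument. As a consequence, Baker's question whether commuting entire functions have the same Julia set has a positive answer unless one of them has an unbounded fast escaping wandering domain.
\end{abstract}

\maketitle

\section{Introduction}

Which holomorphic maps commute with a given one? The question is as old as iteration theory, and the answer depends on the surface on which the maps act. For a non-constant holomorphic self-map $f$ of a Riemann surface $X$, the \emph{centralizer} of $f$ is
$$
\Zn(f):=\{g:X\to X \text{ holomorphic and non-constant}:\ g\circ f=f\circ g\}.
$$
It contains the iterates $f^n$, and the problem is to decide what else it can contain.

On the sphere the answer is due to Julia, Fatou and Ritt \cite{Ritt23}. Two commuting rational maps of degree at least two have a common iterate, unless they are power, Chebyshev or Latt\`es maps. In the unit disc there is more room. By the work of Cowen \cite{Cowen} and of Contreras, D\'{\i}az-Madrigal and Gumenyuk \cite{CDG1,CDG2}, a map $g$ commuting with a non-elliptic self-map $f$ has a simultaneous linearization coefficient, which measures how many iterates of $f$ the map $g$ is worth. This number need not be rational. The same three authors recently proved that $\Zn(f)$ contains a continuous one-parameter semigroup as soon as the identity is not isolated in it \cite{CDG3}.

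In the plane much less is known. Baker showed that the centralizer of a transcendental entire function is countable \cite{B62,B68}, so it contains no flow. Whether it can contain an ``irrational iterate'' is unknown, and the commutation problem for entire functions is open; see e.g.\ \cite{ACE}. Centralizers have been computed for exponential maps \cite{B58}, and for functions subject to special assumptions on their factorizations and critical values \cite{Ng}.

In this paper we solve the problem for a class defined by a condition on the size of $|f|$ alone. We call a non-constant entire function $f$ \emph{locally proper} if for every $R>0$ all components of $\{|f|<R\}$ are bounded. This is the case whenever the minimum modulus $m(r,f):=\min_{|z|=r}|f(z)|$ is unbounded.

\begin{theorem}\label{T:main}
Let $f$ and $g$ be commuting, locally proper, transcendental entire functions. Then there exist a transcendental entire function $h$, an affine map $L$ commuting with $h$, and integers $i,j\in\Z$ and $k,l\ge1$ such that
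$$
f=L^{i}\circ h^{k},\qquad g=L^{j}\circ h^{l}.
$$
The map $L$ is a translation or a rotation of finite order. Moreover, $f$ and $g$ have the same Julia set.
\end{theorem}

Any two functions of this form commute, so the description is complete. Under a quantitative form of local properness, no assumption on $g$ is needed and translations do not occur. For $R>|f(0)|$, let $\Omega_f(R)$ be the component of $\{|f|<R\}$ containing $0$.

\begin{theorem}\label{T:half}
Let $f$ be a transcendental entire function of order less than $1/2$. More generally, suppose that $f$ is transcendental entire and some iterate $F$ of $f$ satisfies
\begin{equation}\label{E:small}
\diam\Omega_F(R)=o(R)\qquad\text{as }R\to+\infty.
\end{equation}
Then every $g\in\Zn(f)$ is either a rotation of finite order, or satisfies $g^n=f^m$ for some $m,n\ge1$.
\end{theorem}

To our knowledge, neither statement was known even for functions of order zero.

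A weaker question, raised by Baker \cite{B84}, is whether commuting transcendental entire functions always have the same Julia set. Bergweiler and Hinkkanen \cite{BH} proved this for functions without fast escaping wandering domains. Benini, Rippon and Stallard \cite{BRS} allowed such domains provided that they are multiply connected, which left the simply connected ones. Multiply connected Fatou components are bounded \cite{B84}, so the next result contains both theorems. It also covers all bounded simply connected domains.

\begin{corollary}\label{C:Baker}
Let $f$ and $g$ be commuting transcendental entire functions. If every fast escaping wandering domain of $f$ is bounded, then $J(g)\subset J(f)$. Hence $J(f)=J(g)$ unless $f$ or $g$ has an unbounded fast escaping wandering domain.
\end{corollary}

Unbounded fast escaping wandering domains exist \cite{EGP}. We do not settle Baker's question for them, nor the commutation problem for functions that are not locally proper.

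The proof of Theorem~\ref{T:main} has two parts. On a component of a sublevel set, a locally proper function is a finite Blaschke product in suitable coordinates, so Ritt's theory applies to it. For Blaschke products this theory was developed by Ng and Wang \cite{NW}. By exhausting the plane we obtain a division theorem for commuting functions, which orders the group generated by $f$ and $g$. The order assigns to $g$ a real number $\theta$, the analogue of the simultaneous linearization coefficient. In the second part we show that, in contrast with the disc, $\theta$ cannot be irrational.

Section~\ref{S:prelim} contains the preliminaries, and the division theorem is proved in Section~\ref{S:div}. Section~\ref{S:proof} is devoted to Theorem~\ref{T:main}, and Section~\ref{S:small} to Theorem~\ref{T:half} and Corollary~\ref{C:Baker}. The examples in Section~\ref{S:conc} show that translations are needed in Theorem~\ref{T:main}, and that the exponents cannot be bounded in terms of $f$.

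\section{Preliminaries and auxiliary results}\label{S:prelim}

\subsection{Notation}
All entire functions are assumed to be non-constant. We write $D_r:=\{|z|<r\}$ and $M(r,u):=\max_{|z|=r}|u(z)|$. Powers of functions denote iterates, and for commuting functions we write $uv$ for $u\circ v$. A \emph{rotation} is a map $z\mapsto p+\omega(z-p)$ with $|\omega|=1$; the identity is a rotation of order one.

We say that $v$ is a \emph{right factor} of $u$ if $u=a\circ v$ with $a$ entire. Right factors can be cancelled: $a\circ v=b\circ v$ implies $a=b$. The \emph{valence} of $u$ on a bounded set is the largest number of times that $u$ takes a value there. It is finite, and it does not increase when $u$ is replaced by a right factor.

\subsection{Two estimates}
By Bohr's theorem (see \cite{Hayman}), there is an absolute constant $c_0\in(0,1]$ with the following property. If $\varphi$ is holomorphic in $\{|z-a|<r\}$, then its image contains a circle centred at $\varphi(a)$ of radius at least $c_0\max_{|z-a|\le r/2}|\varphi(z)-\varphi(a)|$. Together with the maximum principle this gives P\'olya's inequality for entire functions,
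\begin{equation}\label{E:Polya}
M(r,\psi\circ\varphi)\ge M\big(c_0M(r/2,\varphi)-2|\varphi(0)|,\ \psi\big),
\end{equation}
whenever the radius on the right is positive.

\begin{lemma}\label{L:quad}
Let $B\ge1$, and let $\psi$ be an entire function with a critical point in $\overline{D_B}$. Put $\eta:=\max_{|z|\le1}|\psi(z)-\psi(0)|$. Then $M(r,\psi)\ge\eta r^2/(8B)$ for all $r\ge4B$.
\end{lemma}

\begin{proof}
Write $\psi(z)=\sum a_kz^k$. By Cauchy's estimates,
$$
\Sigma:=\sum_{k\ge2}k|a_k|B^{k-1}\le\frac{B\,M(r,\psi)}{r^2}\sum_{k\ge2}k\,4^{2-k}\le\frac{4B\,M(r,\psi)}{r^2}.
$$
The critical point gives $|a_1|\le\Sigma$. Hence $\eta\le\sum_{k\ge1}|a_k|\le2\Sigma$.
\end{proof}

\subsection{Commuting entire functions}\label{SS:comm}
Let $f$ be a transcendental entire function. Its Julia set $J(f)$ is perfect and is the closure of the repelling periodic points \cite{B68}. If a disc meets $J(f)$, then its image under $f^k$ contains a given non-exceptional point for all large $k$. Applying this to many disjoint small discs, we see that
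\begin{equation}\label{E:val}
\text{the valence of $f^k$ on a disc meeting $J(f)$ tends to $\infty$ with $k$.}
\end{equation}

Let $x$ be a repelling fixed point of $f^q$ with multiplier $\lambda$. Its \emph{Poincar\'e function} $\Lambda_x$ is the entire function with $\Lambda_x(0)=x$, $\Lambda_x'(0)=1$ and $\Lambda_x(\lambda\zeta)=f^q(\Lambda_x(\zeta))$. Let $g\in\Zn(f)$ have local degree $d$ at $x$. Then $y:=g(x)$ is a fixed point of $f^q$ with multiplier $\lambda^d$, and a comparison of Taylor series gives
\begin{equation}\label{E:Poin}
g(\Lambda_x(\zeta))=\Lambda_y(\nu\zeta^d)\qquad\text{for some }\nu\ne0.
\end{equation}
In particular, $g(J(f))\subset J(f)$. Also, by Montel's theorem,
\begin{equation}\label{E:Montel}
g^{-1}(J(f))\subset J(f)\quad\text{implies}\quad J(g)\subset J(f).
\end{equation}
A polynomial in $\Zn(f)$ is a translation or a rotation of finite order \cite{B58}.

Fix $R_*$ such that $M(r,f)>r$ for $r\ge R_*$. Put $\mu_0:=R_*$ and $\mu_{k+1}:=M(\mu_k,f)$. The \emph{fast escaping set} of $f$ is $A(f):=\bigcup_{l\ge0}f^{-l}(A_*)$, where
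$$
A_*:=\{z:\ |f^k(z)|\ge\mu_k\text{ for all }k\ge0\}.
$$
We use the following facts from \cite{BH} and \cite{RS}.
\begin{enumerate}
\item[(A1)] $J(f)=\partial A(f)$ and $J(f)\cap A_*\ne\emptyset$.
\item[(A2)] If a Fatou component $U$ meets $A(f)$, then $U$ is wandering and $f^l(\overline U)\subset A_*$ for some $l$. Such a $U$ is called a \emph{fast escaping wandering domain}.
\item[(A3)] If $g\in\Zn(f)$ is transcendental, then $g^{-1}(A(f))\subset A(f)$.
\end{enumerate}

\begin{lemma}\label{L:level}
If $g\in\Zn(f)$ is transcendental, then $g(J(f)\cap A_*)\subset A_*$.
\end{lemma}

\begin{proof}
Let $z\in J(f)\cap A_*$ and let $V$ be a disc centred at $z$. Choose a periodic point $x$ so close to $z$ that the disc of radius $3|z-x|$ about $x$ lies in $V$. The orbit of $x$ is bounded and $|f^k(z)|\ge\mu_k$. By Bohr's theorem, for large $k$ the set $f^k(V)$ contains a circle surrounding $D_{c_0\mu_k/2}$. Since $g$ is transcendental,
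$$
\sup_{g(V)}|f^k|=\sup_{f^k(V)}|g|\ge M(c_0\mu_k/2,\,g)\ge\mu_k
$$
for all large $k$. The inequality $\sup_{g(V)}|f^k|\ge\mu_k$ then holds for every $k$, because its failure for one index would imply its failure for all later ones. Now let $V$ shrink to $z$.
\end{proof}

\subsection{Locally proper functions}
Let $\LP$ denote the class of locally proper entire functions; it includes the polynomials. The domains $\Omega_u(R)$ increase and exhaust $\C$. So $u\in\LP$ if and only if they are all bounded.

If $u\in\LP$ and $\Delta$ is a bounded simply connected domain, then each component $V$ of $u^{-1}(\Delta)$ is bounded and simply connected, and $u:V\to\Delta$ is proper. We write $\deg(u|V)$ for its degree. In particular $u$ is surjective. If the degrees on the domains $\Omega_u(R)$ are bounded, then $u$ is a polynomial. Thus a transcendental $u\in\LP$ takes every value infinitely often, and we then put $\deg u:=\infty$.

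Finally, let $\Sym(u)$ be the group of affine maps $L$ with $u\circ L=u$.

\begin{lemma}\label{L:P}
Let $u$ and $v$ be entire functions.
\begin{enumerate}
\item[(a)] $u\circ v\in\LP$ if and only if $u\in\LP$ and $v\in\LP$.
\item[(b)] A transcendental $u\in\LP$ has infinitely many critical values.
\item[(c)] If $u\in\LP$, then $\Sym(u)$ is a finite cyclic group of rotations.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ``if'' part is immediate. Let $u\circ v\in\LP$ and $V:=\Omega_{u\circ v}(R)$. Let $W$ be the component of $\{|u|<R\}$ containing $v(0)$. Then $V$ is a bounded component of $v^{-1}(W)$, so $v:V\to W$ is proper and $W=v(V)$ is bounded. Both $V$ and $W$ exhaust $\C$ as $R\to\infty$. Hence each component of a sublevel set of $|u|$ lies in some $W$, and each component of a sublevel set of $|v|$ lies in some $V$.

(b) Suppose that the critical values lie in $D_{R_0}$, and let $R>R_0$. The part of $\Omega_u(R)$ where $|u|>R_0$ is an unbranched covering of an annulus. Each of its components is therefore an annulus bounded on one side by $\partial\Omega_u(R)$, so there is only one component. It follows that $\deg(u|\Omega_u(R))$ does not depend on $R$, and $u$ is a polynomial.

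(c) A periodic function is bounded on a line. So $\Sym(u)$ contains no non-trivial translation. It is therefore commutative, and its elements have a common fixed point $p$. Their multipliers are $n$-th roots of unity, where $n$ is the local degree of $u$ at $p$.
\end{proof}

\subsection{Ritt's theorems}
Let $A,a,B,b$ be non-constant polynomials with $A\circ a=B\circ b$. We need two classical results of Ritt \cite{Ritt22} and Engstrom; see \cite[Section~2]{ZM}.
\begin{enumerate}
\item[(R1)] The polynomials $a$ and $b$ have a common right factor whose degree is $\gcd(\deg a,\deg b)$.
\item[(R2)] Suppose that $\deg a$ and $\deg b$ are coprime and at least $2$. Then, after one affine change of the variable and affine changes of the two values, $(a,b)$ or $(b,a)$ is either a pair of Chebyshev polynomials or a pair $\big(z^sP(z^m),\,z^m\big)$, where $P$ is a polynomial and $\gcd(s,m)=1$.
\end{enumerate}
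Here (R2) is Ritt's second theorem, applied after the greatest common left factor of $A$ and $B$ has been removed.

\section{Division of commuting functions}\label{S:div}

We start with greatest common right factors, which go back to Eremenko and Rubel \cite{ER}.

\begin{lemma}\label{L:gcd}
For $u,v\in\LP$ there exist $a,b,e\in\LP$ such that
\begin{equation}\label{E:gcd}
u=a\circ e,\qquad v=b\circ e,
\end{equation}
and $(a,b):\C\to\C^2$ is injective outside a countable set.
\end{lemma}

\begin{proof}
Near each point, the map $(u,v)$ parametrizes an irreducible germ of an analytic curve in $\C^2$. Let $Y$ be the set of these germs. The injective local parametrizations of the germs make $Y$ a Riemann surface. It is Hausdorff, since two distinct irreducible germs at a point meet only at that point.

The natural map $e:\C\to Y$ is holomorphic and onto, and $(u,v)=(a,b)\circ e$ with $a,b$ holomorphic on $Y$. Distinct branches meet in isolated points, so $(a,b)$ is injective outside a countable set.

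The surface $Y$ is neither compact nor hyperbolic, so it is $\C$ or $\C\setminus\{0\}$. In the second case $e=\exp\circ\,e_1$ with $e_1$ entire. Then the periodic function $a\circ\exp$ would be locally proper by Lemma~\ref{L:P}(a), contrary to Lemma~\ref{L:P}(c). Hence $Y=\C$, and $a,b,e\in\LP$ by Lemma~\ref{L:P}(a).
\end{proof}

\begin{definition}
For $u,v\in\LP$ as in \eqref{E:gcd}, put $N(u,v):=\deg b$. Thus $N(v,u)=\deg a$.
\end{definition}

The set $u(v^{-1}(w))=a(b^{-1}(w))$ has at most $N(u,v)$ points, and it has exactly that many for all $w$ outside a countable set. So $N(u,v)$ does not depend on the choice of $e$. For $u,v,s\in\LP$ this description gives
\begin{equation}\label{E:N}
N(u\circ s,\,v\circ s)=N(u,v),\qquad N(u,s)\le N(u,v)\,N(v,s).
\end{equation}
Moreover, $N(u,v)=1$ if and only if $v$ is a right factor of $u$.

We call $R>0$ \emph{regular} for $H\in\LP$ if no critical value of $H$ has modulus $R$. This excludes only countably many $R$. Since right factors of $H$ are surjective, a radius that is regular for $H$ is regular for every left factor of $H$.

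\begin{proposition}\label{P:Ritt}
Let $u,v,A,B\in\LP$ satisfy $A\circ u=B\circ v$. Take $a,b,e$ as in Lemma~\ref{L:gcd}, and put $H:=A\circ a=B\circ b$.
\begin{enumerate}
\item[(a)] If $R$ is regular for $H$ and $V$ is a component of $\{|H|<R\}$, then $\deg(a|V)$ and $\deg(b|V)$ are coprime.
\item[(b)] If $N(v,u)=\infty$, then $m:=N(u,v)$ is finite. Moreover, there is a rotation $\rho\in\Sym(A)$ of order $m$ such that $u$ maps each fibre of $v$ onto an orbit of $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The domains $V$, $a(V)$, $b(V)$ are components of $\{|H|<R\}$, $\{|A|<R\}$, $\{|B|<R\}$, respectively. They are bounded by analytic Jordan curves, and all five maps are unbranched coverings on these curves.

Glue to $V$, $a(V)$ and $b(V)$, along their boundaries, the connected unbranched coverings of $\C\setminus D_R$ whose degrees are those of $H$, $A$ and $B$ on these domains. Each of the three resulting surfaces is conformally equivalent to $\C$. In these coordinates $H$, $A$ and $B$ extend to polynomials $\hat H$, $\hat A$ and $\hat B$. The boundary coverings induced by $a$ and $b$ extend to coverings between the attached parts. So $a$ and $b$ extend to polynomials $\hat a$ and $\hat b$, with
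$$
\hat A\circ\hat a=\hat B\circ\hat b=\hat H,\qquad V=\hat H^{-1}(D_R).
$$
They have the same degrees and the same critical points as $a|V$ and $b|V$.

A common right factor of $\hat a$ and $\hat b$ is a right factor of $\hat H$, so its fibres through points of $V$ lie in $V$. As $(a,b)$ is injective outside a countable set, such a factor has degree one. Now apply (R1).

(b) Here $a$ is transcendental. Let $V:=\Omega_H(R)$ with $R$ large and regular. By Lemma~\ref{L:P}(b), $a|V$ has at least three critical values. So $\hat a$ is not affinely equivalent to a power map or to a Chebyshev polynomial.

Put $m:=\deg(b|V)$. If $m\ge2$, then (R2) shows that $(\hat a,\hat b)=(z^sP(z^m),z^m)$ in suitable coordinates, with $\gcd(s,m)=1$. Therefore $b|V$ has exactly one critical point $p$, and its local degree there is $m$. Moreover, for a generator $\sigma$ of the deck group of $b|V$ there is an automorphism $\rho_R$ of $a(V)$, of order $m$, such that $a\circ\sigma=\rho_R\circ a$.

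Let $R\to\infty$. If $m=1$ for all $R$, then $b$ is affine and we take $\rho=\id$. Otherwise $p$ and $m$ do not depend on large $R$. Then $b$ is a polynomial of the form $\alpha(z-p)^m+\beta$, and we may take for $\sigma$ the rotation by $2\pi/m$ about $p$. The maps $\rho_R$ agree on the domains $a(V)$, which exhaust $\C$. So they define an automorphism $\rho$ of $\C$ of order $m$, that is, a rotation.

The fibres of $b$ are the orbits of $\sigma$, and $a$ maps them onto orbits of $\rho$. Finally,
$$
A\circ\rho\circ a=B\circ b\circ\sigma=B\circ b=A\circ a,
$$
so $\rho\in\Sym(A)$.
\end{proof}

\begin{lemma}\label{L:sym}
If $v\in\LP$ is transcendental, then the orders of the groups $\Sym(v^n)$, $n\ge1$, are bounded.
\end{lemma}

\begin{proof}
These groups are finite and cyclic, and they increase with $n$. So we may assume that they all consist of rotations about $0$. Let $n_1<n_2$ be the two smallest positive exponents occurring in the Taylor series of $v$ at $0$.

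Suppose that $\Sym(v^n)$ has order $k$, and let $\omega:=e^{2\pi i/k}$. Then $v^{n-1}\circ v=B\circ\pi$, where $\pi(z):=z^k$ and $B\in\LP$. Since the fibres of $v$ are infinite, $N(\pi,v)=\infty$. By Proposition~\ref{P:Ritt}(b), $v$ maps the fibres of $\pi$ onto the orbits of a rotation $\rho$ of finite order. Hence for some $j$ the equality $v(\omega z)=\rho^j(v(z))$ holds on an uncountable set, and so everywhere. Comparing Taylor coefficients gives $\omega^{n_1}=\omega^{n_2}$. Thus $k\le n_2-n_1$.
\end{proof}

For commuting functions, the rotation in Proposition~\ref{P:Ritt}(b) turns out to be trivial.

\begin{theorem}\label{T:div}
Let $u,v\in\LP$ be commuting transcendental functions with $N(v,u)=\infty$. Then $u=d\circ v$ for a transcendental $d\in\LP$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:Ritt}(b), applied with $A=v$ and $B=u$, the number $m:=N(u,v)$ is finite. It suffices to prove that $m=1$, for then $d:=a\circ b^{-1}$ has the required properties. We estimate $N(u^n,v^n)$ from above and from below.

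By \eqref{E:N}, $N(u^{i+1}v^j,u^iv^{j+1})=m$ for all $i,j\ge0$, and hence $N(u^n,v^n)\le m^n$. Using \eqref{E:N} again,
$$
\infty=N(v,u)=N(v^n,uv^{n-1})\le N(v^n,u^n)\,N(u^n,uv^{n-1})\le m^{n-1}N(v^n,u^n).
$$
So $N(v^n,u^n)=\infty$. Proposition~\ref{P:Ritt}(b), applied to $u^n$ and $v^n$, shows that $N(u^n,v^n)$ is at most the order of $\Sym(v^n)$. By Lemma~\ref{L:sym}, the sequence $N(u^n,v^n)$ is bounded.

Now fix $n$ and let $V:=\Omega_{u^nv^n}(R)$, where $R$ is large and regular for $u^nv^n$. For $0\le i\le n-1$, the domain $V_i:=u^iv^{n-1-i}(V)$ is a component of $\{|u^{n-i}v^{i+1}|<R\}$. Degrees multiply under composition, so
$$
\frac{\deg(u^n|V)}{\deg(v^n|V)}
=\prod_{i=0}^{n-1}\frac{\deg(u^{i+1}v^{n-1-i}|V)}{\deg(u^{i}v^{n-i}|V)}
=\prod_{i=0}^{n-1}\frac{\deg(u|V_i)}{\deg(v|V_i)}
=\prod_{i=0}^{n-1}\frac{\deg(a|e(V_i))}{\deg(b|e(V_i))}.
$$
The domains $e(V_i)$ exhaust $\C$ as $R\to\infty$. So for large $R$ each denominator in the last product equals $m$. Each numerator is prime to $m$, by Proposition~\ref{P:Ritt}(a) with $A=u^{n-1-i}v^{i+1}$ and $B=u^{n-i}v^i$. Thus the left-hand side has denominator $m^n$ in lowest terms.

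On the other hand, write $u^n=a_n\circ e_n$ and $v^n=b_n\circ e_n$ as in Lemma~\ref{L:gcd}. The left-hand side then equals $\deg(a_n|e_n(V))/\deg(b_n|e_n(V))$. Therefore $m^n\le\deg b_n=N(u^n,v^n)$. Since the right-hand side is bounded in $n$, we get $m=1$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

Throughout this section, $f$ and $g$ are as in Theorem~\ref{T:main}.

\subsection{An ordered group}
Let $G\cong\Z^2$ be the free abelian group on two symbols $f$ and $g$, written multiplicatively. For $d\in G$, let $q(d)$ be the exponent of $g$ in $d$. An element whose exponents are non-negative represents a function in $\LP$. Every $d\in G$ is a quotient $u/v$ of two such elements, and we always choose them different from $1$, so that $u$ and $v$ are transcendental.

We write $d\succeq1$ if $N(u,v)<\infty$. By \eqref{E:N}, this does not depend on the choice of $u$ and $v$, and the elements $d\succeq1$ are closed under multiplication. By Proposition~\ref{P:Ritt}(b), $d\succeq1$ or $d^{-1}\succeq1$. We obtain a total preorder on $G$, compatible with multiplication. The strict inequality $d\succ1$ means that $N(v,u)=\infty$; for instance, $f\succ1$ and $g\succ1$. We call $d$ \emph{neutral} if $d\succeq1$ and $d^{-1}\succeq1$.

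By Theorem~\ref{T:div}, each $d=u/v\succ1$ is represented by a transcendental function, again denoted by $d$, which is defined by $u=d\circ v$. Cancelling right factors, one checks that this function does not depend on the choice of $u$ and $v$, and that products in $G$ are represented by compositions. In particular, if $1\prec d\prec d'$, then $d$ is a right factor of $d'$.

The preorder is Archimedean:
\begin{equation}\label{E:arch}
\text{if $d\succ1$ and $d'\succ1$, then $d^k\succ d'$ for some $k$.}
\end{equation}
Otherwise $d'\succeq d^{k+1}\succ d^k$ for every $k$. Then all iterates of $d$ would be right factors of $d'$, contrary to \eqref{E:val}.

This already proves the statement about Julia sets. By \eqref{E:arch} we have $f^k=d\circ g$ for some $k$ and some $d\in\Zn(f)$. If $g(z)\in J(f)$, then $f^k(z)\in d(J(f))\subset J(f)$, and so $z\in J(f)$. By \eqref{E:Montel}, $J(g)\subset J(f)$. The opposite inclusion follows by symmetry.

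\subsection{A distortion estimate}
Let
$$
\mathcal R:=\{1\}\cup\{u\in G:\ 1\prec u\prec f^4\}.
$$
For $u\in\mathcal R$, define
$$
s_u:=\max_{|z|\le1}|u(z)-u(0)|,\qquad \alpha_u(\zeta):=u(0)+s_u\zeta,\qquad \tilde u:=\alpha_u^{-1}\circ u.
$$
Thus $\tilde u(0)=0$ and $M(1,\tilde u)=1$.

\begin{lemma}\label{L:dist}
For every $r>0$, the number $B(r):=\sup_{u\in\mathcal R}M(r,\tilde u)$ is finite. Moreover, there is $C>1$ such that for all $u,u'\in\mathcal R$,
\begin{equation}\label{E:dist}
s_{u'}\le C^{1+n}s_u,\qquad |u'(0)-u(0)|\le C^{1+n}s_u,\qquad\text{where }n:=|q(u')-q(u)|.
\end{equation}
\end{lemma}

\begin{proof}
Each $u\in\mathcal R$ is a right factor of $f^4$. So on any disc $D_r$, $r>1$, the functions $\tilde u$ have uniformly bounded valence. Given a sequence of them, pass to a subsequence along which the solutions of $\tilde u\in\{0,1\}$ in $D_r$ accumulate only at a finite set. By Montel's theorem, a further subsequence converges locally uniformly off that set. The limit is not $\infty$, because $|\tilde u|\le1$ on $D_1$. By the maximum principle the convergence is locally uniform in $D_r$. Hence $\{\tilde u\}$ is a locally bounded family. By the normalization, it has no constant limit function.

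It follows that for every fixed entire function $w$, the ratio $\diam u(w(\overline{D_1}))/s_u$ stays between two positive constants, and $|u(w(0))-u(0)|/s_u$ is bounded, as $u$ ranges over $\mathcal R$.

Let $u,u'\in\mathcal R$ and $|q(u')-q(u)|\le1$. We have $f^{-4}\prec u'/u\prec f^4$, and $1\prec g\prec f^k$ for some fixed $k$ by \eqref{E:arch}. So $u'/u$ lies in a fixed finite subset of $G$. Hence $u\circ w=u'\circ w'$, where $w$ and $w'$ belong to a fixed finite set of entire functions. By the previous paragraph, $s_{u'}/s_u$ and $|u'(0)-u(0)|/s_u$ are bounded by a constant independent of $u$ and $u'$.

Finally, every $j\in\Z$ is of the form $q(u)$ with $u\in\mathcal R$. Indeed, by \eqref{E:arch} there is a largest $i\in\Z$ with $f^i\prec g^j$, and then $1\prec g^jf^{-i}\prec f^2$. So any $u,u'\in\mathcal R$ are joined by a chain of at most $n+1$ steps of the kind just considered. This gives \eqref{E:dist}.
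\end{proof}

\subsection{The irrational case does not occur}
We claim that $G$ contains a neutral element other than $1$. Suppose that it does not. Then $G$ is an Archimedean totally ordered group. By H\"older's theorem there is an order-preserving injective homomorphism $c:G\to\R$ with $c(f)=1$. In particular, $\theta:=c(g)$ is irrational and $c(G)$ is dense in $\R$.

By Dirichlet's approximation theorem, there are $d_1,d_2,\ldots\in G$ with
$$
0<c(d_n)\le n^{-2},\qquad |q(d_n)|\le n^2.
$$
We shall find a region in which each of $d_1,\dots,d_N$ has a critical point. Their composition then grows doubly exponentially in $N$, which Lemma~\ref{L:dist} forbids. Below, all constants are independent of $n$ and $N$.

Let $p$ be a critical point of $f$, and put $B:=B(1+|p|)\ge1$. Fix $N$. Choose $t_0,\dots,t_l\in G$ with
$$
0=c(t_0)<c(t_1)<\dots<c(t_l)=1,\qquad c(t_{i+1})-c(t_i)<\min_{n\le N}c(d_n).
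$$
The function $f$ is the composition of the functions $t_{i+1}/t_i$. By the chain rule, there is an $i$ such that $t_i(p)$ is a critical point of $t_{i+1}/t_i$. Put $t:=t_i$. Since $t_{i+1}/t_i$ is a right factor of each of $d_1,\dots,d_N$, the point $t(p)$ is critical for all these functions.

The elements $t$, $d_nt$ and $w:=d_N\cdots d_1t$ belong to $\mathcal R$, because $1+\sum n^{-2}<4$. For $n\le N$, put
$$
\psi_n:=\alpha_t^{-1}\circ d_n\circ\alpha_t.
$$
The point $\tilde t(p)\in\overline{D_B}$ is critical for $\psi_n$. We have $\psi_n\circ\tilde t=\alpha_t^{-1}\circ(d_nt)$ and $\tilde t(\overline{D_1})\subset\overline{D_1}$. So \eqref{E:dist} gives
$$
|\psi_n(0)|\le C^{1+n^2},\qquad \max_{|\zeta|\le1}|\psi_n(\zeta)-\psi_n(0)|\ge\frac{s_{d_nt}}{s_t}\ge C^{-1-n^2}.
$$
By Lemma~\ref{L:quad}, $M(r,\psi_n)\ge C^{-1-n^2}r^2/(8B)$ for $r\ge4B$. Hence there is a constant $C_1>1$ such that
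$$
c_0M(r/2,\psi_n)-2|\psi_n(0)|\ge r^{3/2}\qquad\text{whenever }r\ge C_1^{1+n^2}.
$$

Choose $r_1$ so large that the sequence defined by $r_{n+1}:=r_n^{3/2}$ satisfies $r_n\ge C_1^{1+n^2}$ for all $n\ge1$. Applying \eqref{E:Polya} $N$ times, we get
$$
M(r_1,\psi_N\circ\dots\circ\psi_1)\ge M(r_2,\psi_N\circ\dots\circ\psi_2)\ge\dots\ge M(r_N,\psi_N)\ge r_{N+1}.
$$
Put $Y:=2r_1/c_0$. By the Schwarz lemma, $M(Y/2,\tilde t)\ge Y/2$. Since $\psi_N\circ\dots\circ\psi_1\circ\tilde t=\alpha_t^{-1}\circ w$, one more application of \eqref{E:Polya} yields
$$
M(Y,\alpha_t^{-1}\circ w)\ge r_{N+1}=r_1^{(3/2)^N}.
$$
On the other hand, $|q(w)-q(t)|\le N^3$, so Lemma~\ref{L:dist} gives
$$
M(Y,\alpha_t^{-1}\circ w)\le\frac{|w(0)-t(0)|+s_wB(Y)}{s_t}\le C^{1+N^3}\big(1+B(Y)\big).
$$
For large $N$ these two inequalities are incompatible. This proves the claim.

\subsection{The rational case}
Let $d=u/v$ be neutral. Then $a$ and $b$ in \eqref{E:gcd} are polynomials. We show that they are affine.

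Suppose that $\deg a\ne\deg b$. Replacing $d$ by $d^{-1}$ if necessary, we may fix $\delta$ with $1<\delta<\deg a/\deg b$. The elements $u_n:=fd^n$, $n\ge0$, belong to $\mathcal R$. They satisfy $u_{n+1}\circ v=u_n\circ u$, and therefore
$$
u_{n+1}\circ b=u_n\circ a.
$$
There is $r_0>1$ such that $a(b^{-1}(\overline{D_r}))\supset\overline{D_{r^\delta}}$ and $M(r,f)\ge r$ for all $r\ge r_0$. Hence $M(r,u_{n+1})\ge M(r^\delta,u_n)$ for $r\ge r_0$. By induction,
$$
M(r_0,u_n)\ge M(r_0^{\delta^n},f)\ge r_0^{\delta^n}.
$$
But by Lemma~\ref{L:dist}, $M(r_0,u_n)$ grows at most exponentially in $n$. This contradiction shows that $\deg a=\deg b$.

By Proposition~\ref{P:Ritt}(a), applied with $R$ large, these degrees are coprime. So both equal $1$, and $u=L\circ v$ for an affine map $L$. Thus every neutral element is represented by an affine map. As before, products of elements $\succeq1$ are represented by compositions.

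The neutral elements form a subgroup of $G$. It is non-trivial by the preceding subsection, and it does not contain $f$. If a non-zero power of $d$ is neutral, then so is $d$. Hence this subgroup is generated by an element $L$ that is part of a basis $\{L,h\}$ of $G$, and we may assume that $h\succ1$. Write $f=L^ih^k$ and $g=L^jh^l$ in $G$. Since $f\succ1$ and $g\succ1$, we have $k,l\ge1$.

These relations are also identities between the corresponding functions. The affine map $L$ commutes with the transcendental function $h$, so it is a translation or a rotation of finite order. \qed

\section{Functions with small sublevel sets}\label{S:small}

\subsection{The centralizer is locally proper}
The next proof uses the polynomial-like restrictions of $f$, in the spirit of Osborne \cite{Osborne}. It also uses a link between trivial components of a filled Julia set and Poincar\'e functions, which was observed for polynomials by Mihaljevi\'c-Brandt and Peter \cite{MBP}.

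\begin{proposition}\label{P:auto}
Let $f$ be a transcendental entire function with $\diam\Omega_f(R)=o(R)$. Then $\Zn(f)\subset\LP$.
\end{proposition}

\begin{proof}
Put $R_n:=2^nR_0$ and $G_n:=\Omega_f(R_n)$. Take $R_0$ so large that $\deg(f|G_0)\ge2$ and $\overline{G_{n+1}}\subset D_{R_n}$ for all $n\ge0$. Since $|f|=R_n$ on $\partial G_n$,
\begin{equation}\label{E:loops}
f(\partial G_n)\cap G_{n+1}=\emptyset.
\end{equation}
Each map $f:G_n\to D_{R_n}$ is polynomial-like. Let $X_n$ be its filled Julia set, that is, the compact set of points whose orbit stays in $G_n$, and let $J_n:=\partial X_n$. By the straightening theorem \cite{DH}, $J_n$ is the closure of the repelling cycles contained in $G_n$, and $f$ has a dense orbit in $J_n$. In particular, the sets $J_n$ increase and their union is dense in $J(f)$.

Each component of $X_n$ is also a component of $X_N$ for every $N\ge n$. Indeed, let $K\subset X_N$ be a connected set meeting $X_n$. Suppose that $f^k(K)\not\subset G_n$ for some $k$. Then $f^k(K)$ meets $\partial G_n$, and so $f^{k+1}(K)\not\subset G_{n+1}$ by \eqref{E:loops}. Repeating this argument, we reach an iterate of $K$ that is not contained in $G_N$, which is impossible. Hence $K\subset X_n$.

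The map $f$ sends components of $X_n$ into components. By a \emph{critical cycle} we mean the union of a periodic cycle of components of some $X_n$, provided that this union contains a critical point of $f$. Critical cycles are compact, forward invariant and pairwise disjoint. Each $X_n$ meets only finitely many of them, since $G_n$ contains only finitely many critical points.

Let $g\in\Zn(f)$. We may assume that $g$ is transcendental.

\smallskip\noindent\textsf{STEP 1.} \emph{There is a repelling periodic point $x$ of $f$ such that $g(x)$ lies in no critical cycle.}

Suppose not, and fix $m$. The set $g(J_m)$ is compact and forward invariant, so it lies in some $X_n$. Repelling periodic points are dense in $J_m$, so $g(J_m)$ lies in a finite union of critical cycles. Since $J_m$ contains a dense orbit, $g(J_m)$ lies in a single critical cycle. The sets $J_m$ increase, so this cycle does not depend on $m$. It follows that $g(J(f))$ lies in a compact forward invariant set. This contradicts (A1) and Lemma~\ref{L:level}.

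\smallskip\noindent\textsf{STEP 2.} \emph{Let $x$ be as in Step 1, let $f^q(x)=x$, and put $y:=g(x)$. Then $\Lambda_y\in\LP$.}

Fix $N$ so large that $y\in X_N$. For $y'$ in the orbit of $y$, let $V_k(y')$ be the component of $f^{-k}(D_{R_N})$ containing $y'$. These domains are bounded and simply connected, and $V_{k+1}(y')$ is relatively compact in $V_k(y')$. Their intersection is the component of $X_N$ containing $y'$.

By the choice of $x$, for large $k$ none of the domains $V_k(y')$ contains a critical point. So $f^q:V_{k+q}(y)\to V_k(y)$ is conformal. Applying the Schwarz lemma to its inverse, we see that $\diam V_k(y)\to0$.

Let $\Delta$ be a disc about $0$ on which $\Lambda_y$ is injective, and let $\mu$ be the multiplier of $f^q$ at $y$. For large $k$, the domain $V_{qk}(y)$ is relatively compact in $\Lambda_y(\Delta)$. The identity $\Lambda_y(\mu^k\zeta)=f^{qk}(\Lambda_y(\zeta))$ then shows that $\Omega_{\Lambda_y}(R_N)\subset\mu^k\Delta$. As $N$ is arbitrary, $\Lambda_y\in\LP$.

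\smallskip
By \eqref{E:Poin} and Lemma~\ref{L:P}(a), $g\circ\Lambda_x\in\LP$, and hence $g\in\LP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:half}]
First let $f$ have order less than $1/2$. By Barry's form of the $\cos\pi\rho$ theorem \cite{Barry}, there is $\kappa>0$ such that $m(t,f)>M(t,f)^\kappa$ on a set of positive lower logarithmic density. This set meets $(r,r^\sigma)$ for some fixed $\sigma>1$ and all large $r$. Hence $\Omega_f(M(r,f)^\kappa)\subset D_{r^\sigma}$. Since $f$ is transcendental, $r^\sigma=o(M(r,f)^\kappa)$. So \eqref{E:small} holds with $F=f$.

Now assume \eqref{E:small}. Then $F$ commutes with no translation $z\mapsto z+\tau$, $\tau\ne0$. Otherwise $F(z)-z$ would be bounded on the line $\R\tau$, and $\diam\Omega_F(R)$ would be at least $R-O(1)$.

Let $g\in\Zn(f)\subset\Zn(F)$. If $g$ is a polynomial, then it is a rotation of finite order; see Section~\ref{SS:comm}. If $g$ is transcendental, then $F,g\in\LP$ by Proposition~\ref{P:auto}. Theorem~\ref{T:main} gives $F=L^ih^k$ and $g=L^jh^l$. The map $L$ commutes with $F$, so it has finite order, say $s$. Then $F^{ls}=h^{kls}=g^{ks}$.
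\end{proof}

\subsection{Baker's question}

\begin{proof}[Proof of Corollary~\ref{C:Baker}]
By \eqref{E:Montel}, it suffices to show that no Fatou component $U$ of $f$ satisfies $g(U)\cap J(f)\ne\emptyset$. Suppose that $U$ does. The open set $g(U)$ meets $A(f)$ by (A1), so $U$ meets $A(f)$ by (A3). By (A2) and the hypothesis, $U$ is bounded and $f^l(\overline U)\subset A_*$ for some $l$.

The set $W:=g(f^l(U))=f^l(g(U))$ is a bounded domain that meets $J(f)$. Since $\partial U\subset J(f)$, Lemma~\ref{L:level} gives
$$
\partial W\subset g(f^l(\partial U))\subset A_*.
$$
Put $W_k:=f^k(W)$, and choose $N$ with $W\subset D_{\mu_N}$. Then $W_k\subset D_{\mu_{k+N}}$. Also $\partial W_k\subset f^k(\partial W)$, so
$$
|f^j|\ge\mu_{k+j}\quad\text{on }\partial W_k\qquad\text{for all }j\ge0.
$$
The domain $W$ contains a periodic point. Taking $j=0$, we see that $W_k\supset D_{\mu_k}$ for all large $k$, and in particular $0\in W_k$.

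Let $F:=f^{N+2}$. If $k$ is large and $\mu_{k+N+1}<R\le\mu_{k+N+2}$, then
$$
\Omega_F(R)\subset W_k\subset D_{\mu_{k+N}}.
$$
As $f$ is transcendental, $\mu_{k+N}=o(\mu_{k+N+1})$. Thus $F$ satisfies \eqref{E:small}.

By Theorem~\ref{T:half}, $f$ and $g$ have a common iterate, so $J(f)=J(g)$. But then $g$ maps the Fatou set of $f$ into itself, contrary to the choice of $U$.
\end{proof}

\section{Concluding remarks}\label{S:conc}

\begin{remark}
Condition \eqref{E:small} holds in other classical situations. For functions of finite order with Fabry gaps, use the theorem of Fuchs \cite{Fuchs} in place of Barry's. The last proof shows that it also holds whenever some bounded domain meets $J(f)$ and has its boundary in $A_*$. This is the case when $A_*$ is a spider's web in the sense of \cite{RS}.
\end{remark}

\begin{example}
Translations cannot be omitted from Theorem~\ref{T:main}. Let $f(z):=z+\sin z$. For $x=\pi/2+2\pi n$ with $n$ large, we have $|f|\ge x$ on the boundary of the square with vertices $\pm x\pm ix$. So $f\in\LP$. It commutes with $g:=f+2\pi$, but $g^n=f^n+2\pi n$ is never an iterate of $f$.
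\end{example}

\begin{example}
The exponents in Theorems~\ref{T:main} and~\ref{T:half} cannot be bounded in terms of $f$. We construct a transcendental function of order zero with an iterative root of order $2^n$ for every $n$.

Let $P$ be a polynomial of degree $D\ge2$. Choose a polynomial $E$ with $E(w)=1+O(w^{D+1})$ at $0$ and $E(w)=O((w-1)^{D+1})$ at $1$. Put
$$
P_t(z):=(z+t)\,E(z/t)+P(z-t)\big(1-E(z/t)\big).
$$
As $t\to+\infty$, both $P_t(z)-(z+t)$ and $P_t(z+t)-P(z)$ tend to $0$ locally uniformly. Hence $P_t\circ P_t\to P$. The degree of $P_t$ exceeds $D$ and does not depend on $t$.

Start from $Q_0(z):=z^2$ and define $Q_m:=(Q_{m-1})_{t_m}$. For $n\le m$, let $Q_{n,m}$ be the $2^{m-n}$-th iterate of $Q_m$. For $n<m$, the degree of $Q_{n,m}$ does not depend on $t_m$, and the coefficients of $Q_{n,m}-Q_{n,m-1}$ tend to $0$ as $t_m\to\infty$.

So if $t_m$ increases fast enough, the limits $h_n:=\lim_{m}Q_{n,m}$ are entire, and $f:=h_0$ has infinitely many non-zero Taylor coefficients $a_k$, with $|a_k|\le e^{-k^2}$ for $k>2$. Thus $f$ is transcendental of order zero, and $h_{n+1}\circ h_{n+1}=h_n$ for all $n$. In particular, roots of arbitrarily high order do not lead to continuous dynamics in the plane.
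\end{example}

\begin{remark}
The essential use of local properness in Theorem~\ref{T:main} is in Proposition~\ref{P:Ritt}. There, the boundary of a component of a sublevel set is a single closed curve, which lets us pass to polynomials. For a function such as $e^z$ these components are unbounded, and we know of no substitute for Ritt's theorems.
\end{remark}

\end{document}
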